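# An identity theorem for Hausdorff dimension, and the Fubini conjecture of Héra, Keleti and Máthé

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E\subset\mathbb R^n$ be any set. Add to it the whole image of every entire map $f:\mathbb R^k\to\mathbb R^n$ for which $f^{-1}(E)$ has positive measure. We prove that the packing dimension does not increase. Neither does the Hausdorff dimension, if the maps have hyper-order zero. Both hypotheses are sharp. We deduce the Fubini conjecture of Héra, Keleti and Máthé in every dimension and codimension, and a projection theorem with no transversality or curvature hypothesis. The main estimate is a Remez inequality for covering numbers that is uniform in the degree.

## 1. Introduction

We write $\dim$ for Hausdorff dimension, $\dim_P$ for packing dimension and $|\cdot|$ for outer Lebesgue measure. For $B\subset\mathbb R^k\times\mathbb R^n$, put $B_t=\{y:(t,y)\in B\}$.

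Héra, Keleti and Máthé [HKM, Conjecture 3.11] conjectured that every nonempty Borel union $B$ of graphs of affine maps $\mathbb R^k\to\mathbb R^n$ satisfies
$$\dim B=k+\operatorname*{ess\,sup}_t\dim B_t .$$
They proved this when $\dim B<k+1$, and showed that the general case implies the Minkowski form of the Kakeya conjecture. The underlying question is whether a family of surfaces can be compressed in one place without being compressed everywhere.

### Previous results

- Keleti [Ke] conjectured that extending segments to full lines never increases the dimension of their union, and proved this in the plane. Keleti and Máthé [KM] showed that it follows from the Kakeya conjecture. Falconer and Mattila [FM] treated positive-measure subsets of hyperplanes. For partial results on packing dimension see [BF, Fi].
- Fässler and Orponen [FO] proved that the dimension of projections is almost surely constant for certain special families.
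- Wang and Zahl [WZ] proved the Kakeya conjecture in $\mathbb R^3$. A recent OpenAI manuscript [OAI] proves local smoothing, and hence the Kakeya conjecture, in all dimensions. See [Wa, Te] for accounts.
- Nadjimzadah [Na] lifted curved Kakeya problems to linear ones in higher dimensions. Polynomial curves were treated over finite fields in [EOT], and over $\mathbb Q_p$, with applications to projections, in [Lo].

### Results

A map $f:\mathbb R^k\to\mathbb R^n$ is *entire* if it extends holomorphically to $\mathbb C^k$. Put $M_f(R)=\max_{|z_i|\le R}|f(z)|$. The map has *hyper-order zero* if, for every $\beta>0$, we have $M_f(R)\le\exp\exp(R^\beta)$ for all large $R$. This class contains polynomials, exponentials and all entire maps of finite order.

**Theorem 1 (identity theorem).** Let $E\subset\mathbb R^k\times\mathbb R^n$ be arbitrary. Let $\mathcal F$ be a nonempty family of entire maps such that
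$$|\{t:(t,f(t))\in E\}|>0\qquad\text{for every }f\in\mathcal F .$$
Let $B$ be the union of their graphs.

(a) We have $\dim_P B\le\dim_P E$, and $\dim_P B_t\le\dim_P E-k$ for every $t$.

(b) If every $f\in\mathcal F$ has hyper-order zero, then $\dim B\le\dim E$, and $\dim B_t\le\dim E-k$ for every $t$.

Both parts are sharp (Section 5). Part (a) fails for maps holomorphic on a disc of any fixed finite radius. For every fixed $\beta>0$, part (b) fails for entire maps with $M_f(R)\le C\exp\exp(R^\beta)$.

**Corollary 2.** For $E\subset\mathbb R^n$, the union of the images of all entire maps $f$ of hyper-order zero with $|f^{-1}(E)|>0$ has Hausdorff dimension $\dim E$. The same holds for packing dimension and all entire maps.

**Theorem 3 (Fubini property).** Let $B\subset\mathbb R^k\times\mathbb R^n$ be a nonempty Borel union of graphs of entire maps of hyper-order zero. Then $\dim B_t\le\dim B-k$ for every $t$, with equality for almost every $t$. In particular, the Héra–Keleti–Máthé conjecture holds for all $k$ and $n$.

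**Corollary 4 (almost every projection is maximal).** Let $X\subset\mathbb R^N$ be Borel. Let $\Phi:\mathbb R^k\times\mathbb R^N\to\mathbb R^n$ be continuous, with each $\Phi(\cdot,x)$ entire of hyper-order zero. Then
$$\dim\Phi(t,X)=\sup_s\dim\Phi(s,X)\qquad\text{for almost every }t.$$
Likewise, if $G\subset GL_N(\mathbb R)$ is a connected Lie subgroup and $\pi$ is linear, then $\dim\pi(gX)$ equals its supremum over $G$ for Haar-almost every $g$.

**Corollary 5.** In a complete locally symmetric space of any rank, the union of all geodesics meeting a set $E$ in positive length has dimension at most $\dim E$. In particular, Nikodym sets in these spaces have full dimension.

These results rest on one inequality. Throughout, $\delta=2^{-L}$ with $L\ge1$ an integer, and $N_\delta(E)$ is the number of dyadic $\delta$-cubes meeting $E$.

**Theorem 6 (Remez inequality for covering numbers).** Let $d\ge1$ and $0<\lambda\le1$. Let $\mathcal F$ be a family of polynomial maps $\mathbb R^k\to\mathbb R^n$ of degree at most $d$, with coefficients of norm at most 1. Suppose that $|\{t\in B(0,1):(t,f(t))\in E\}|\ge\lambda$ for each $f\in\mathcal F$. Then
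$$N_\delta\{f(0):f\in\mathcal F\}\le\Big(\frac{2+L/d}{\lambda}\Big)^{Cd}\,\delta^kN_\delta(E),$$
where $C$ depends only on $k$ and $n$.

For $d\le L$, a factor $(cL/d)^d$ is unavoidable.

### What is new

The case $d=1$ of Theorem 6 is a Kakeya estimate, and we claim no priority for it. The idea of combining quaternionic positivity with a three-dimensional time variable comes from [OAI], as described in [Te]. Section 2 develops a self-contained capacity version of it, in the style of Bedford–Taylor [BT] and Alesker [Al]. No theorem of [OAI] is assumed. For the idea of lifting curves to lines see [Na].

For fixed degree, and so for the conjecture of [HKM], one could also start from [OAI] and lift. That route does not give Theorem 1. Curves of degree $d$ lift to lines in dimension about $nd$. Fibrewise products of planar Besicovitch sets show that any Kakeya inequality there loses about $L^{nd}$. Approximating even $e^t$ within $\delta$ takes degree about $L/\log L$, and this loss is then a power of $\delta$.

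The main new step, in Section 3, replaces $L$ by $L/d$. This is what gives the sharp classes in Theorem 1. We do not settle the case of a fixed finite-dimensional real-analytic family that is not entire.

## 2. A capacity

It is essential that the constants in the statements of this section do not depend on the dimension $m$.

Identify $\mathbb R^3$ with the imaginary quaternions, with basis $\mathbf e_1,\mathbf e_2,\mathbf e_3$. Let $X_m=\mathbb R^m\otimes\mathbb R^3=(\mathbb R^3)^m\subset\mathbb H^m$. For a real function $u$ on $X_m$, define the Hermitian quaternionic matrix
$$(Hu)_{ab}=\sum_{\mu,\nu=1}^3\frac{\partial^2u}{\partial x_{a\mu}\,\partial x_{b\nu}}\;\mathbf e_\mu\overline{\mathbf e_\nu}.$$
It depends linearly on the real Hessian, and equals $\xi\xi^*$ when $D^2u=\xi\otimes\xi$. Thus $D^2u\ge0$ implies $Hu\ge0$. Also $\operatorname{tr}Hu=\Delta u$, and
$$b^*Hu(x)\,b=\Delta_q\,u(x+b\otimes q)\big|_{q=0}\qquad(b\in\mathbb R^m,\ q\in\mathbb R^3).\tag{1}$$

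We use the following classical linear algebra [Al, As]. A Hermitian quaternionic matrix $A$ is unitarily diagonalizable with real eigenvalues. Their product $\det A$, the Moore determinant, is a homogeneous polynomial of degree $m$ in the real components of $A$. If $S$ is triangular with unit diagonal, then $\det(SAS^*)=\det A$.

Call a continuous function $u$ *psh* if $b^*(Hu)b\ge0$ as a distribution for every $b\in\mathbb H^m$. This is a local property. It is preserved by translation, mollification and locally uniform limits. If $u,v$ are psh and $\Psi$ is convex and nondecreasing in each variable, then $\Psi(u,v)$ is psh. In particular $\max(u,v)$ is psh.

Let $\mathcal P_m$ be the class of negative psh functions on $X_m$ that tend to 0 at infinity and have $D^2u\in L^\infty$. These functions are Lipschitz and satisfy $|\nabla u|^2\le C_u|u|$. For bounded $F\subset X_m$, define
$$\mathcal M(u)=m!\int\det Hu,\qquad \operatorname{Cap}F=\inf\{\mathcal M(u):u\in\mathcal P_m,\ u\le-1\text{ on }F\}.$$
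This capacity is monotone. It is invariant under translations and under orthogonal maps of $\mathbb R^m$.

**Lemma 7 (comparison).** Let $u,v$ be locally $C^{1,1}$ psh functions on $X_m$, with $v\le0$ and $u\to0$ at infinity. If $\Omega$ is bounded and open and $u<v$ on $\partial\Omega$, then $\int_\Omega\det Hv\le\int\det Hu$.

*Proof.* We first show that $\int\det H\varphi=0$ for $\varphi\in C_c^\infty$. Let $D$ be the symmetric multilinear form associated with $\det$. By Fourier inversion, the integral is a multiple of
$$\int_{\xi_1+\dots+\xi_m=0}D(\xi_1\xi_1^*,\dots,\xi_m\xi_m^*)\prod_j\hat\varphi(\xi_j).$$
If $\sum\xi_j=0$, some nonzero $b\in\mathbb H^m$ satisfies $\xi_j^*b=0$ for all $j$. So $\det(\sum s_j\xi_j\xi_j^*)=0$ for all real $s_j$, and the integrand vanishes.

Mollification extends the identity to compactly supported $C^{1,1}$ functions. Suppose two locally $C^{1,1}$ functions $u,w$ agree outside a compact set $K$. Applying the identity to $\chi u$ and $\chi w$, where $\chi$ is a cutoff equal to 1 near $K$, gives $\int_K\det Hu=\int_K\det Hw$.

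Now choose $\epsilon>0$ with $u<v-3\epsilon$ on $\partial\Omega$. Let $\max_\epsilon$ be a smooth convex nondecreasing function that equals $\max$ when its arguments differ by at least $\epsilon$. Put $w=v-2\epsilon$ on $\Omega$, and $w=\max_\epsilon(u,v-2\epsilon)$ elsewhere. Then $w$ is psh, is locally $C^{1,1}$, and equals $u$ near infinity. Hence $\int_\Omega\det Hv\le\int\det Hw=\int\det Hu$. ∎

**Lemma 8 (subadditivity).** $\operatorname{Cap}(F_1\cup F_2)\le\operatorname{Cap}F_1+\operatorname{Cap}F_2$.

*Proof.* Take $u_i\in\mathcal P_m$ with $u_i\le-1$ on $F_i$, and put $g=\min(u_1,u_2)$. Let $u$ be the supremum of all psh functions below $g$. Then $u_1+u_2\le u\le g$.

Since $g$ is Lipschitz, translating the competitors shows that $u$ is Lipschitz. The competitors are closed under maxima, so by Dini's theorem $u$ is a locally uniform limit of them. Hence $u$ is psh.

For some $C$ we have $\frac12(g(x+h)+g(x-h))\le g(x)+C|h|^2$. Therefore $\frac12(u(x+h)+u(x-h))-C|h|^2$ is a competitor, and is at most $u(x)$. So $D^2u$ is bounded above. As $\Delta u\ge0$, it is bounded, and $u\in\mathcal P_m$.

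At almost every $x_0$, the function $u$ has a second-order Taylor polynomial $P$. Suppose that $u(x_0)<g(x_0)$ and that $HP$ is positive definite. For small $\epsilon$, and then small $r$, the function $P-\epsilon|x-x_0|^2+\epsilon r^2/2$ is psh. It lies below $g$ on $B(x_0,r)$ and strictly below $u$ on the boundary of this ball. Taking its maximum with $u$ in the ball gives a competitor exceeding $u$ at $x_0$, a contradiction.

Thus $\det Hu=0$ almost everywhere on $\{u<g\}$. Also $D^2u=D^2u_i$ almost everywhere on $\{u=u_i\}$. Hence $\mathcal M(u)\le\mathcal M(u_1)+\mathcal M(u_2)$. ∎

For $0\le\phi\in C_c^\infty(\mathbb R^3)$, let $U_\phi=\phi*|\cdot|^{-1}$. For nonempty bounded $K\subset\mathbb R^3$, let
$$\operatorname{cap}K=\inf\Big\{\int\phi:\ U_\phi\ge1\text{ on }K\Big\}$$
be the Newtonian capacity. Clearly $\operatorname{Cap}K\le4\pi\operatorname{cap}K$. A ball of radius $r$ has $\operatorname{cap}\le Cr$. For $\epsilon\le1/2$, the $\epsilon$-neighbourhood of a unit segment has $\operatorname{cap}\le C/\log(1/\epsilon)$, as one sees by testing with smoothed arc length.

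**Lemma 9 (products).** For bounded $F\subset X_m$ and $K\subset\mathbb R^3$, we have $\operatorname{Cap}(F\times K)\le C\operatorname{Cap}F\cdot\operatorname{cap}K$.

*Proof.* On the negative quadrant, $\Psi(\alpha,\beta)=-(\alpha^{-2}+\beta^{-2})^{-1/2}$ is convex, increasing and homogeneous of degree one. Its gradient is bounded. Its Hessian has rank one and norm $O((|\alpha|+|\beta|)^{-1})$.

Take $u\in\mathcal P_m$ with $u\le-1$ on $F$, and $\phi$ with $U_\phi\ge1$ on $K$. Put
$$v=-\sqrt m\,U_\phi,\qquad \kappa=\sqrt m\int\phi,\qquad w(x,y)=\Psi(u(x),v(y)).$$
The bounds $|\nabla u|^2\le C_u|u|$ and $|\nabla v|^2\le C_v|v|$ show that $w\in\mathcal P_{m+1}$. Moreover $w\le-(1+1/m)^{-1/2}$ on $F\times K$.

Consider the locally $C^{1,1}$ function
$$w'=-\big(u(x)^{-2}+|y|^2/\kappa^2\big)^{-1/2}=u\,(1+|z|^2)^{-1/2},\qquad z=|u|\,y/\kappa .$$
For $y\ne0$ we have $w'=\Psi(u,-\kappa/|y|)$, and $1/|y|$ is harmonic. Hence, almost everywhere,
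$$Hw'=(1+|z|^2)^{-3/2}(Hu\oplus0)+\xi\xi^*$$
for some vector $\xi$, so $w'$ is psh. The last diagonal entry is
$$|\xi_{m+1}|^2=\Delta_yw'=3|u|^3\kappa^{-2}(1+|z|^2)^{-5/2}.$$
A triangular change of basis removes the other entries of $\xi$ and fixes $Hu\oplus0$. Therefore $\det Hw'=(1+|z|^2)^{-3m/2}\,|\xi_{m+1}|^2\det Hu$, and
$$\int\det Hw'\,dy=3\kappa\det Hu\int_{\mathbb R^3}(1+|z|^2)^{-(3m+5)/2}dz\le C\kappa\,m^{-3/2}\det Hu .$$
So $\mathcal M(w')\le C\mathcal M(u)\int\phi$.

Finally, $w/w'\to1$ at infinity. Lemma 7, applied to $(1+\epsilon)w'$ and $w$ on large balls, gives $\mathcal M(w)\le\mathcal M(w')$ as $\epsilon\to0$. Multiplying $w$ by $(1+1/m)^{1/2}$ at most doubles $\mathcal M(w)$. ∎

**Lemma 10 (volume).** Suppose $0\le\phi\in C_c^\infty(\mathbb R^3)$ and $\phi\ge1$ on $K$. Then every open $\Omega\subset K^m$ satisfies $|\Omega|\le(\sup U_\phi)^m\operatorname{Cap}\Omega$.

*Proof.* Put $s=\sup U_\phi$ and $v=-(2ms)^{-1}\sum_aU_\phi(x_a)\ge-\frac12$. The matrix $Hv$ is diagonal, with entries $2\pi\phi(x_a)/(ms)$. If $u\in\mathcal P_m$ and $u\le-1$ on $\Omega$, Lemma 7 gives $\mathcal M(u)\ge m!\,(2\pi/(ms))^m|\Omega|\ge s^{-m}|\Omega|$. ∎

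**Lemma 11 (extension along lines).** Let $F,G\subset X_m$ be bounded, let $0<r\le\rho$, and let $M\ge1$ be an integer. Suppose each point of $G$ can be written as $x+b\otimes q_0$, with $b\in\mathbb R^m$, so that the following holds. There are $M$ collinear $r$-separated points $q_i$ within distance $\rho$ of $q_0$ such that $x+b\otimes\overline B(q_i,r)\subset F$. Then
$$\operatorname{Cap}G\le\Big(\frac{C\rho\log(2M)}{Mr}\Big)^m\operatorname{Cap}F.$$

*Proof.* Let $u\in\mathcal P_m$ with $u\le-1$ on $F$. By (1) and mollification, $\psi(q)=u(x+b\otimes q)$ is subharmonic on $\mathbb R^3$. It is negative, and at most $-1$ on the balls $\overline B(q_i,r)$.

The function $V(q)=\sum_i r/\max(|q-q_i|,r)$ is harmonic off these balls, tends to 0 at infinity, and is at most $C\log(2M)$. By the maximum principle, $\psi\le-V/(C\log(2M))$. Since $V(q_0)\ge Mr/\rho$, we get $u\le-Mr/(C\rho\log(2M))$ on $G$. Now rescale $u$. ∎

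## 3. Proof of the Remez inequality

From now on, constants depend only on $k$ and $n$. Write $\mathbf e=\mathbf e_1$. On a tensor product $\mathbb R^d\otimes V$, matrices of size $d\times d$ act on the first factor, and $\langle v,z\rangle\in V$ denotes contraction with $v\in\mathbb R^d$. All norms are Euclidean.

**Proposition 12.** Let $d=4^J\le L$ with $J\ge1$. Let $T$ be a symmetric $d\times d$ matrix with spectrum in $[3,4]$, let $v\in\mathbb R^d$ be a unit vector, and put $\nu(t)=(t-T)^{-1}v$. Let $\mathcal G$ be a family of curves
$$g(t)=c_g+\langle\nu(t),a_g\rangle,\qquad c_g\in[-\tfrac12,\tfrac12]^n,\quad a_g\in\mathbb R^d\otimes\mathbb R^n,\quad|a_g|\le2^{-d}.$$
Suppose each $S_g=\{t\in[0,1):(t,g(t))\in E\}$ has $|S_g|\ge\lambda>0$. Then $A=\{c_g:g\in\mathcal G\}$ satisfies
$$N_\delta(A)\le\Big(\frac{CL}{\lambda d}\Big)^{Cd}\delta N_\delta(E).$$

We will lift the curves to lines and extend these through a tree of time intervals. On a short interval only a few lifted coordinates affect the curve, so Lemma 11 can be applied in low dimension. Each time the interval grows we add coordinates. The new coordinates lie near line segments, and the small capacity of segments supplies the gain $d^{-nd}$.

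*Proof.* Put
$$\ell=\lceil2L/d\rceil,\qquad \eta=2^{-\ell d}\le\delta^2,\qquad d_j=4^{-j}d,$$
$$r_0=1,\qquad r_j=2^{-\ell4^j}\quad(1\le j\le J).$$
Then $r_j^{d_j}=\eta$ for $j\ge1$. Also $r_J=\eta$ and $\eta\sqrt d\le\delta\le2^{-d}$.

**Step 1: the lines.** Let $C_1=10\sqrt n$. A *lift* of $g$ is a map
$$Z(q)=(a_g-Tb)\otimes\mathbf e+b\otimes q+h,\qquad q\in\mathbb R^3,$$
where $b\in\mathbb R^d\otimes\mathbb R^n$ and $h\in X_{nd}$ satisfy
$$|b|\le C_1\sqrt d,\qquad|\langle v,b\rangle-c_g|\le C_1\delta,\qquad|h|\le C_1\delta .$$
We have $|Z(q)|\le C\sqrt d$ for $|q|\le2$. Since $\langle\nu(t),(t-T)b\rangle=\langle v,b\rangle$,
$$\langle\nu(t),Z(t\mathbf e)\rangle=g(t)\otimes\mathbf e+O(\delta)\qquad(0\le t\le1).\tag{2}$$

**Step 2: a tree of subspaces.** The intervals of *level* $j$ are the dyadic intervals $I\subset[0,1)$ of length $r_j$. Let $t_I$ be the left endpoint of $I$. The *children* of $I$ are its subintervals of level $j+1$.

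We define subspaces $W_I\subset\mathbb R^d$, with dimension $w_I$ and orthogonal projection $P_I$. Put $W_{[0,1)}=\mathbb R^d$. If $I$ has level $j$ and $I'$ is a child of $I$, put
$$W_{I'}=P_I\mathcal K,\qquad\mathcal K=\operatorname{span}\{(t_{I'}-T)^{-i}v:1\le i\le d_{j+1}\}.$$
Thus $W_{I'}\subset W_I$, and $w_I\le d_j$ at level $j$.

For $t\in I'$, expand $\nu(t)=\sum_{i\ge0}(t_{I'}-t)^i(t_{I'}-T)^{-i-1}v$. Since $\|(t_{I'}-T)^{-1}\|\le\frac12$, we get $|P_I\nu(t)-P_{I'}\nu(t)|\le2^{-d_{j+1}}\eta$. Summing along the tree gives, at every level,
$$|\nu(t)-P_I\nu(t)|\le\eta\qquad(t\in I).\tag{3}$$

These subspaces are nearly invariant under $T$. Let $\rho_I=\operatorname{rank}((1-P_I)TP_I)$. As $T$ is symmetric, the commutator $[T,P_I]$ has rank at most $2\rho_I$. Since $T\mathcal K\subset\mathcal K+\mathbb Rv$,
$$TW_{I'}\subset W_{I'}+\mathbb RP_Iv+\operatorname{range}[T,P_I].$$
So $\rho_{I'}\le1+2\rho_I$, and $\rho_I\le2^j-1$ at level $j$. For $U=W_I\ominus W_{I'}$ we have $P_U=P_I-P_{I'}$. Therefore
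$$\operatorname{rank}\big(P_UT(1-P_U)\big)=\operatorname{rank}\big(P_U[P_U,T]\big)\le2^{j+3}.\tag{4}$$

**Step 3: good intervals.** An interval of level $J$ is *good for $g$* if it meets $S_g$. An interval of level $j<J$ is good for $g$ if at least a fraction $\lambda_j=2^{-j-2}\lambda$ of its children are. By downward induction, $S_g$ has density at most $\sum_{i\ge j}\lambda_i$ in any interval of level $j$ that is not good. Hence $[0,1)$ is good for every $g$.

For $I$ of level $j$, let $F_I\subset X_{1+nw_I}$ be the set of points $(q,P_IZ(q))$, where $|q-t_I\mathbf e|\le r_j$ and $Z$ is a lift of a curve for which $I$ is good. Here $W_I$ is identified isometrically with $\mathbb R^{w_I}$. Put
$$\Sigma_j=\sum_{I\text{ of level }j}d^{\,nw_I}\operatorname{Cap}F_I .$$

**Step 4: the bottom level.** Let $I$ have level $J$. By (3), $|P_I\nu(t_I)|\ge\frac14-\eta\ge\frac18$, so this vector spans $W_I$. By (2) and (3), for $|q-t_I\mathbf e|\le\eta$ we have
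$$\langle P_I\nu(t_I),Z(q)\rangle=g(t_I)\otimes\mathbf e+O(\delta).$$
Let $N_I$ be the number of $\delta$-cubes meeting $E$ in the column above $I$. Each $g$ is 1-Lipschitz on $[0,1]$. So if $I$ is good for $g$, then $(t_I,g(t_I))$ is within $O(\delta)$ of one of these cubes.

Thus $F_I$ is covered by $N_I$ products, each of a ball of radius $\eta$ and $n$ balls of radius $C\delta$. Lemmas 8 and 9 give $\operatorname{Cap}F_I\le C\eta\delta^nN_I$. Summing over $I$,
$$\Sigma_J\le Cd^n\delta^{n+1}N_\delta(E).\tag{5}$$

**Step 5: adding coordinates.** Let $I$ have level $j<J$, let $I'$ be a child, and put $U=W_I\ominus W_{I'}$. Let $Y_{I'}$ be the set of all $P_UZ(q)$, where $Z$ is any lift and $|q|\le2$. We claim that
$$d^{\,nw_I}\operatorname{Cap}(F_{I'}\times Y_{I'})\le\exp\big(C2^j(d_j+\log d)\big)\;d^{\,nw_{I'}}\operatorname{Cap}F_{I'} .\tag{6}$$

Choose an orthonormal basis of $U$ that diagonalizes $P_UTP_U$ on $U$, with eigenvalues $\theta_i\in[3,4]$. Let $b_{i\alpha}$, $1\le\alpha\le n$, be the coordinates of $P_Ub$. Put $\sigma=P_UT(1-P_U)b$ and $\epsilon=2^{-d_j}$. Since $|a_g|+|h|\le C\epsilon$, the coordinates of $P_UZ(q)$ are
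$$b_{i\alpha}(q-\theta_i\mathbf e)-\sigma_{i\alpha}\mathbf e+O(\epsilon).\tag{7}$$
Divide the pairs $(Z,q)$ into classes by specifying three things.

1. The point $q$, up to an error $\epsilon/\sqrt d$. There are at most $(C\sqrt d/\epsilon)^3$ choices.
2. The vector $\sigma$, up to an error $\epsilon$. By (4), there are at most $(C\sqrt d/\epsilon)^{n2^{j+3}}$ choices.
3. The integer parts of all the $b_{i\alpha}$. A ball of radius $C\sqrt d$ in $\mathbb R^{nd_j}$ has volume at most $(C'\sqrt{d/d_j})^{nd_j}$, so there are at most $(C2^j)^{nd_j}$ choices.

Within one class, each coordinate (7) lies in the $C\epsilon$-neighbourhood of a fixed segment of length at most 6. This neighbourhood has $\operatorname{cap}\le C/d_j=C4^j/d$. Apply Lemma 9 once for each of the $n\dim U$ coordinates. The class then contributes at most
$$(C4^j)^{nd_j}\,d^{-n\dim U}\operatorname{Cap}F_{I'}$$
to the capacity of $F_{I'}\times Y_{I'}$. Summing over the classes by Lemma 8 proves (6).

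**Step 6: going up one level.** Each point of $F_I$ lies on a line $q\mapsto(q,P_IZ(q))$ with real direction $(1,P_Ib)$. At least $M=\lceil\lambda_jr_j/r_{j+1}\rceil$ children $I'$ are good for the underlying curve. For each of them, the line maps $\overline B(t_{I'}\mathbf e,r_{j+1})$ into $F_{I'}\times Y_{I'}$, viewed as a subset of $X_{1+nw_I}$.

Apply Lemma 11 with $r=r_{j+1}$ and $\rho=2r_j$, and then Lemma 8. Since $\log(2M)\le C\ell4^j$ and $1+nw_I\le2nd_j$,
$$\operatorname{Cap}F_I\le(C\ell\,8^j/\lambda)^{2nd_j}\sum_{I'}\operatorname{Cap}(F_{I'}\times Y_{I'}).$$
Together with (6), this gives
$$\Sigma_j\le(C\ell\,8^j/\lambda)^{2nd_j}\exp\big(C2^j(d_j+\log d)\big)\,\Sigma_{j+1}.$$
The sums over $j<J$ of $(j+1)d_j$, of $2^jd_j$ and of $2^j\log d$ are all $O(d)$. Write $F=F_{[0,1)}$. From (5) we obtain
$$d^{\,nd}\operatorname{Cap}F=\Sigma_0\le(C\ell/\lambda)^{Cd}\,\delta^{n+1}N_\delta(E).\tag{8}$$

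**Step 7: large times.** Put $m=1+nd$ and $R=1/\eta$. Let $G$ be the set of all $(q,Z(q))$, where $Z$ is any lift and $|q|\le3R$. Lemma 11 with $M=r=1$ gives
$$\operatorname{Cap}G\le(CR)^m\operatorname{Cap}F.\tag{9}$$

Use an orthonormal basis of $\mathbb R^d$ whose first vector is $v$. Let $\mathcal C$ be the set of $b'\in(-1,1)^{nd}$ with $\operatorname{dist}(\langle v,b'\rangle,A)<\delta$. Then $|\mathcal C|\ge c\,\delta^nN_\delta(A)$. Let $\Omega$ be the open set of all points
$$(t\mathbf e+\tau,\ tb'\otimes\mathbf e+z),\qquad R<t<2R,\quad b'\in\mathcal C,$$
where $\tau$ and the $nd$ components of $z$ are orthogonal to $\mathbf e$ and have length less than $\eta$.

We check that $\Omega\subset G$. Given such a point, choose $g$ with $|\langle v,b'\rangle-c_g|<\delta$, and set
$$b=(t-T)^{-1}(tb'-a_g),\qquad h=z-b\otimes\tau .$$
Then $|b-b'|=|(t-T)^{-1}(Tb'-a_g)|\le6\sqrt{nd}\,\eta\le6\sqrt n\,\delta$. It follows that $|b|\le2\sqrt{nd}$ and $|h|\le3\sqrt n\,\delta$. So $(b,h)$ defines a lift $Z$ of $g$, and $Z(t\mathbf e+\tau)=tb'\otimes\mathbf e+z$, as required.

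We have $|\Omega|\ge(\pi\eta^2R)^m|\mathcal C|$. Also $\Omega\subset K^m$, where $K\subset\mathbb R^3$ is the centred cylinder along $\mathbf e$ of length $4R$ and radius $\eta$. Take $\phi$ with $1_K\le\phi\le1_{2K}$. Then $\sup U_\phi\le C\eta^2\log(R/\eta)\le C\eta^2\ell d$. Lemma 10 and (9) give
$$(\pi\eta^2R)^m|\mathcal C|\le(C\eta^2\ell d)^m(CR)^m\operatorname{Cap}F .$$
Hence $\delta^nN_\delta(A)\le(C\ell)^m\,d\cdot d^{\,nd}\operatorname{Cap}F$. The proposition follows from (8), since $\ell\le3L/d$. ∎

**Proof of Theorem 6.** Assume $\mathcal F\ne\emptyset$ and $N_\delta(E)<\infty$. Increasing $d$ by a factor of at most 4, assume $d=4^J$ with $J\ge1$. If $d>L$ the claim is trivial, because $N_\delta\{f(0)\}\le C2^{nL}$ and $\delta^kN_\delta(E)\ge\lambda$. So let $d\le L$. We may assume that $E$ is a union of $\delta$-cubes and that the values $f(0)$ lie in distinct $\delta$-cubes.

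We first reduce to one time variable. Delete every column of $E$ that contains more than $N=2\lambda^{-1}\delta^kN_\delta(E)$ cubes. The bases of these columns have total measure at most $\lambda/2$. By polar coordinates and averaging, there is a unit vector $\omega\in\mathbb R^k$ such that at least $c\lambda\,\#\mathcal F$ of the maps satisfy
$$|\{x\in[0,1]:(x\omega,f(x\omega))\in E\}|\ge\mu:=c\lambda .$$
Keep only these maps. The polynomials $x\mapsto f(x\omega)$ have coefficients at most $C^d$. Their graphs meet
$$E_\omega=\{(x,y):\mu/2\le x\le1,\ |y|\le C^d,\ (x\omega,y)\in E\}$$
over sets of measure at least $\mu/2$. Moreover $\delta N_\delta(E_\omega)\le CN$.

Now put $\zeta_i=3+i/d$ and $Q(t)=\prod_{i=1}^d(t-\zeta_i)$. The polynomial $p(t)=t^df(\mu\omega/2t)$ has coefficients at most $C^d$, and its $t^d$ coefficient is $f(0)$. For $\kappa>0$, partial fractions give
$$g(t):=\kappa\frac{p(t)}{Q(t)}=\kappa f(0)+\sum_i\frac{\kappa\,p(\zeta_i)/Q'(\zeta_i)}{t-\zeta_i}.$$
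Here $|Q'(\zeta_i)|=(i-1)!\,(d-i)!/d^{d-1}\ge C^{-d}$. Take $\kappa=C_2^{-d}$ with $C_2$ large. Then $g$ has the form required in Proposition 12, with $T=\operatorname{diag}(\zeta_i)$, $v=d^{-1/2}(1,\dots,1)$ and $c_g=\kappa f(0)$.

Let $E'$ be the image of $E_\omega$ under $(x,y)\mapsto(t,\kappa t^dy/Q(t))$, where $t=\mu/2x$. This map is $C^d/\mu$-Lipschitz, so $\delta N_\delta(E')\le(C^d/\mu)^{n+1}N$. Since $|dt/dx|\ge\mu/2$, the graph of each $g$ meets $E'$ over a subset of $[0,1]$ of measure at least $\mu^2/4$. Apply Proposition 12 to $E'$, and use $N_\delta\{f(0)\}\le C\kappa^{-n}N_\delta\{c_g\}$. ∎

## 4. The dimension theorems

**Lemma 13.** Let $1\le p\le L$ and $0<\lambda\le1$. Let $\mathcal F$ be a family of entire maps with $M_f(1)\le1$ and $M_f(2^p)\le1/\delta$. Suppose each graph meets $E$ over a subset of $B(0,1)$ of measure at least $\lambda$. Then
$$N_\delta\{f(0):f\in\mathcal F\}\le C\delta^{k-\gamma}N_\delta(E),\qquad\gamma=\frac Cp\log\frac{2+p}{\lambda}.$$

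*Proof.* Let $d=\lceil2L/p\rceil$. By Cauchy's estimates, the degree $d$ Taylor polynomial of $f$ has coefficients of norm at most 1. It differs from $f$ on $B(0,1)$ by at most $M_f(2^p)2^{-pd}\le\delta$. Apply Theorem 6 to the closed $\delta$-neighbourhood of $E$. ∎

**Proof of Theorem 1 and Corollary 2.** We first bound the slices. By translation, it suffices to treat $B_0$. Split $\mathcal F$ into countably many subfamilies and rescale. We may then assume that $M_f(1)\le1$, and that each graph meets $E$ over a subset of $B(0,1)$ of positive measure. Fix $\epsilon>0$.

(a) Let $s>\dim_PE$. Cover $E$ by countably many bounded sets $E_i$ with $N_\delta(E_i)\le C_i\delta^{-s}$. For each $f$ there are an index $i$ and a rational $\lambda\in(0,1]$ such that the graph meets $E_i$ over a subset of $B(0,1)$ of measure at least $\lambda$.

For each pair $(i,\lambda)$, choose $p$ so large that $\gamma\le\epsilon$. Split the corresponding maps according to an integer bound for $M_f(2^p)$. By Lemma 13, the values at 0 of each resulting subfamily have upper box dimension at most $s-k+\epsilon$. There are countably many subfamilies, so $\dim_PB_0\le s-k+\epsilon$.

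(b) Let $s>\dim E$. Put $L_j=\lceil(1+\epsilon)^j\rceil$ and $\delta_j=2^{-L_j}$. Choose dyadic cubes with $\sum(\text{side})^s\le1$ such that each point of $E$ lies in arbitrarily small ones. Enlarge each cube with side in $(\delta_{j+1},\delta_j]$ to a dyadic $\delta_j$-cube, and let $E_j$ be the union of these. Then
$$E\subset\limsup_jE_j,\qquad N_{\delta_j}(E_j)\le\delta_{j+1}^{-s}\le2^s\delta_j^{-(1+\epsilon)s}.$$
By the Borel–Cantelli lemma, for each $f$ there are infinitely many $j$ such that
$$|\{t\in B(0,1):(t,f(t))\in E_j\}|\ge j^{-2}.\tag{10}$$

Put $p_j=a\log_2j$. Choose the constant $a=a(\epsilon)$ so that Lemma 13, with $p=p_j$ and $\lambda=j^{-2}$, has $\gamma\le\epsilon$ for all large $j$. Since $f$ has hyper-order zero, for all $j\ge j_0(f)$ we have
$$M_f(2^{p_j})=M_f(j^a)\le\exp\exp\sqrt j\le1/\delta_j .\tag{11}$$

Let $A_j$ be the set of values $f(0)$ of those $f$ satisfying (10) and (11). Then $B_0\subset\limsup A_j$. For large $j$, Lemma 13 gives
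$$N_{\delta_j}(A_j)\le C2^s\delta_j^{\,k-\epsilon-(1+\epsilon)s}.$$
Hence $\dim B_0\le(1+\epsilon)s+\epsilon-k$.

Letting $\epsilon$ and $s$ decrease proves both slice bounds.

For Corollary 2, apply the slice bounds at 0 to the set $\mathbb R^k\times E$ and the family of all translates $f(t+\cdot)$. This works because taking the product with $\mathbb R^k$ raises both dimensions by exactly $k$. The constant maps give the reverse inequality. Finally, Corollary 2 applied to the maps $t\mapsto(t,f(t))$ gives the bounds for $B$ in Theorem 1. ∎

**Proof of Theorem 3.** The inequality for every $t$ is Theorem 1(b) with $E=B$. For the equality we use the following case of [HKM, Theorem 2.14].

> Let $B'\subset\mathbb R^k\times\mathbb R^n$ be Borel, let $0<\beta\le n$, and suppose $\dim B'_t\le\beta$ for all $t$. Then there is a set $G\subset B'$ with $\dim(B'\setminus G)\le k+\beta$ such that $|\{t:(t,f(t))\in G\}|=0$ for every Lipschitz $f:\mathbb R^k\to\mathbb R^n$.

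The function $t\mapsto\dim B_t$ is Lebesgue measurable [MM, Remark 6.2]. Suppose equality fails on a set of positive measure. Then there are $\beta$ with $0<\beta<\dim B-k$, and a compact set $S$ of positive measure, such that $\dim B_t\le\beta$ on $S$.

Apply the quoted theorem to $B'=B\cap(S\times\mathbb R^n)$. Each of our maps agrees on $S$ with a Lipschitz map. So each graph meets $B'\setminus G$ over almost all of $S$. Theorem 1(b) now gives $\dim B\le k+\beta$, a contradiction. ∎

**Proof of Corollary 4.** If $X$ is compact, the union of the graphs of the maps $\Phi(\cdot,x)$, $x\in X$, is closed, and Theorem 3 applies.

In general, let $0<\sigma<\dim\Phi(s,X)$. The analytic set $\Phi(s,X)$ carries a Frostman measure of exponent $\sigma$. By the Jankov–von Neumann selection theorem, this measure is the image of a finite Borel measure on $X$. A compact set $K\subset X$ of positive measure then has $\dim\Phi(s,K)\ge\sigma$. So $\dim\Phi(t,X)\ge\dim\Phi(t,K)\ge\sigma$ for almost every $t$. Let $\sigma$ tend to the supremum along a sequence.

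For the group statement, use the charts $t\mapsto\exp(\sum t_iA_i)g_0$, where $(A_i)$ is a basis of the Lie algebra. Near each $g_0$, the function $\dim\pi(gX)$ is almost everywhere equal to a constant $D(g_0)\ge\dim\pi(g_0X)$. The function $D$ is locally constant, hence constant. ∎

**Proof of Corollary 5.** Pass to the universal cover $\mathbb R^p\times G/K$, where $G$ is semisimple with involution $\sigma$. The Cartan map $gK\mapsto\operatorname{Ad}(g\sigma(g)^{-1})$ is an immersion into a space of matrices. It sends the geodesic $g\exp(tY)K$ to $\operatorname{Ad}(g)\,e^{2t\operatorname{ad}Y}\operatorname{Ad}(\sigma(g))^{-1}$, which is entire of finite order. Use the identity map on $\mathbb R^p$. Immersions preserve Hausdorff dimension, so Corollary 2 applies. ∎

## 5. Sharpness

In all three examples $k=1$.

**The growth condition in Theorem 1(b).** Fix $0<\theta\le1$. Put $L_j=2^j$ and $d_j=\lfloor\theta L_j/\log_2(j+1)\rfloor$. Since the harmonic series diverges, we can choose $t_j\in[1,2]$ so that the sets
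$$S_j=\{t\in[1,2]:|t-t_j|\le1/(j+1)\}$$
cover each point of $[1,2]$ infinitely often. Write each $x\in[0,\frac14)$ as $\sum_{j\ge1}x_j$ with $x_j\in2^{-L_{j+1}}\mathbb Z\cap[0,2^{-L_j})$. Define
$$f_x(t)=\sum_jx_j(1-t/t_j)^{d_j},\qquad\text{so that }f_x(0)=x.$$

On the disc $|t|\le R$, the terms with $j+1\ge(1+R)^{2\theta}$ are at most $2^{-L_j/2}$. Each of the others is at most $(1+R)^{2^j}$. Hence $f_x$ is entire and $M_{f_x}(R)\le C\exp\exp(R^{3\theta})$.

On $S_j$, the terms from the $j$th onward sum to $O(j\epsilon_j)$, where $\epsilon_j=2^{-(1+\theta)L_j}$. The earlier terms give at most $2^{L_j}$ different functions, which are uniformly Lipschitz on $[1,2]$.

Now take all maps $(f_{x^1},\dots,f_{x^n})$, and let $E$ be the union of their graphs over $[1,2]$. The part of $E$ over $S_j$ is covered by $O(j^n2^{nL_j}/\epsilon_j)$ cubes of side $\epsilon_j$. Therefore
$$\dim E\le1+\frac n{1+\theta},\qquad\text{whereas}\qquad\dim B_0=n.$$
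The slice bound fails for every $n$, and the bound for $B$ fails for large $n$.

**Entire maps in Theorem 1(a).** Consider the functions
$$\sum_{i\ge1}\varepsilon_i2^{-i}(1-t/2)^{\lfloor\theta i\rfloor},\qquad\varepsilon_i\in\{0,1\}.$$
They are holomorphic on $|1-t/2|<2^{1/\theta}$, which contains any given disc when $\theta$ is small. Their values at 0 fill $[0,1]$. On $[1,2]$ they are uniformly Lipschitz, and the $i$th term is $O(2^{-(1+\theta)i})$. Taking $n$-tuples as before gives $\dim_PE\le1+n/(1+\theta)$ and $\dim_PB_0=n$.

**The factor $(L/d)^d$ in Theorem 6.** Let $n=1$, $d\le L$ and $t_i=\frac12+\frac i{2L}$. Consider the following degree $d$ version of the Perron tree:
$$f(t)=\sum_{i=1}^L\varepsilon_i2^{-i}(1-t/t_i)^d,\qquad\varepsilon_i\in\{0,1\}.$$
The values $f(0)$ occupy $2^L$ dyadic $\delta$-intervals. On $[t_{j-1},t_j]$, the terms with $i\ge j$ contribute at most
$$2^{-j}\sum_{l\ge0}2^{-l}\Big(\frac{l+1}L\Big)^d\le2^{-j}(Cd/L)^d .$$
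The other terms give at most $2^j$ functions, each $2d$-Lipschitz on $[\frac12,1]$. So the union $E$ of the graphs over $[\frac12,\frac34]$ satisfies
$$\delta N_\delta(E)\le Cd\,2^{L/2}+2^L(Cd/L)^d\le2^L(C'd/L)^d .$$
Normalizing the coefficients costs a further factor $C^d$. Thus the constant in Theorem 6 is at least $(cL/d)^d$, already for $\lambda=\frac14$.
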